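\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\O{\mathcal{O}}
\def\J{\mathcal{J}}
\def\ord{\mathrm{ord}}
\def\lct{\mathrm{lct}}
\def\vol{\mathrm{vol}}
\def\Supp{\mathrm{Supp}}
\def\eps{\varepsilon}
\def\ge{\geqslant}
\def\le{\leqslant}

\title{Log canonical thresholds and average vanishing orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The average order of vanishing of a linear system along a divisor controls both the K-stability of Fano varieties and the constants in the subspace theorem of Ru and Vojta. It is superadditive for divisors with simple normal crossings, but not for divisors in special position. We prove that it is superadditive with weights $a_i$ whenever the pair $(X,\sum a_iD_i)$ is log canonical. For an arbitrary reduced divisor, we bound the failure of superadditivity by the multiplier ideal. As a consequence, we extend the Ru--Vojta inequalities for rational points and for entire curves to divisors in arbitrary position.
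\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{section:intro}

Let $X$ be a smooth variety\footnote{Varieties are projective and complex, except in the statements about rational points. Coefficients of divisors are rational.} of dimension $n$, let $L$ be a Cartier divisor on $X$, and let $W\subseteq H^0(X,L)$ be a non-zero subspace.

\begin{definition}
\label{definition:S}
Let $E$ be a prime divisor over $X$. The \emph{average vanishing order} of $W$ along $E$ is the number
$$
S\big(W,E\big)=\frac{1}{\dim W}\sum_{t\ge 1}\dim\Big\{s\in W\ \Big\vert\ \ord_E(s)\ge t\Big\}.
$$
If $L$ is big, we put
$$
\beta\big(L,E\big)=\liminf_{m\to\infty}\frac{S\big(H^0(X,mL),E\big)}{m}=\frac{1}{\vol(L)}\int_0^{\infty}\vol\big(L-tE\big)\,dt.
$$
\end{definition}

Let $A(E)$ be the log discrepancy of $E$ with respect to $X$. Comparing $A(E)$ with vanishing orders gives the basic invariants of Fano varieties.

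\begin{example}
\label{example:Fano}
Suppose that $X$ is a Fano variety. Its global log canonical threshold, studied by Cheltsov and Shramov in \cite{ChSh08}, is the infimum of $A(E)/T(E)$, where $T(E)$ is the supremum of $\ord_E(D)$ over all effective $D\sim_{\Q}-K_X$. If we replace the supremum $T(E)$ by the average $\beta(-K_X,E)$, we get the stability threshold, which is at least $1$ exactly when $X$ is K-semistable (see \cite{FuOd18}, \cite{BlJo20}).
\end{example}

The same averages occur in Diophantine approximation. There one has to deal with several divisors at once, and the key fact is the following.

\begin{example}
\label{example:snc}
Let $D_1,\ldots,D_q$ be prime divisors on $X$ that intersect properly, for instance with simple normal crossings. Autissier's filtration method (see \cite{Au11}, \cite{RuVo20}) gives
\begin{equation}
\label{equation:snc}
S\big(W,E\big)\ge\sum_{i=1}^{q}S\big(W,D_i\big)\,\ord_E\big(D_i\big).
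\end{equation}
\end{example}

Some condition on the position of the divisors is needed here.

\begin{example}
\label{example:hyperplanes}
Let $D_1,\ldots,D_q$ be distinct hyperplanes in $\mathbb{P}^n$, let $W$ be the space of linear forms, and let $E$ be the divisor obtained by blowing up a linear subspace $\Lambda$. Then $S(W,D_i)=1/(n+1)$ and $S(W,E)=\mathrm{codim}(\Lambda)/(n+1)$. Thus \eqref{equation:snc} fails already for three concurrent lines in $\mathbb{P}^2$. If we give the $i$-th summand a weight $a_i\ge 0$, the inequality reads
$$
\mathrm{codim}\big(\Lambda\big)\ge\sum_{D_i\supseteq\Lambda}a_i.
$$
This holds for all $\Lambda$ if and only if $(\mathbb{P}^n,\sum a_iD_i)$ is log canonical (cf.~\cite{Mu06}).
\end{example}

Our main result says that log canonicity is sufficient for every variety, every collection of divisors and every linear system. From now on, $D_1,\ldots,D_q$ are arbitrary distinct prime divisors on~$X$.

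\begin{theorem}
\label{theorem:main}
Suppose that $(X,\sum a_iD_i)$ is log canonical, where $a_i>0$. Then
$$
S\big(W,E\big)\ge\sum_{i=1}^{q}a_i\,S\big(W,D_i\big)\,\ord_E\big(D_i\big)
$$
for every prime divisor $E$ over $X$.
\end{theorem}

By Example~\ref{example:hyperplanes}, the hypothesis is also necessary in the case of hyperplanes.

Suppose that $E$ computes the log canonical threshold of an effective divisor $D$, that is, $A(E)=\lct(X,D)\,\ord_E(D)$. Applying Theorem~\ref{theorem:main} to $\lct(X,D)D$, we get a minimum principle.

\begin{corollary}
\label{corollary:minimum}
Suppose that $L$ is big and that $E$ computes the log canonical threshold of an effective divisor with components $D_1,\ldots,D_q$. Then
$$
\frac{\beta(L,E)}{A(E)}\ge\min_{i}\beta\big(L,D_i\big).
$$
\end{corollary}

In particular, if all components of $D$ destabilize a Fano variety, then so does every divisor that computes $\lct(X,D)$.

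Instead of lowering the weights, one can subtract a term supported where the pair is not log canonical. Let $\J^-(D)$ be the multiplier ideal of $(1-\eps)D$ for $0<\eps\ll 1$.

\begin{theorem}
\label{theorem:multiplier}
Put $D=D_1+\ldots+D_q$. Then
$$
S\big(W,E\big)\ge\Big(\ord_E\big(D\big)-\ord_E\big(\J^-(D)\big)\Big)\min_{i}S\big(W,D_i\big)
$$
for every prime divisor $E$ over $X$.
\end{theorem}

Let us turn to the applications. For a finite set $\Sigma$ of places of a number field, we write $m_\Sigma(x,\,\cdot\,)$ for the proximity function of a divisor or of an ideal sheaf, and $h_L$ for the height. The following result is the General Theorem of Ru and Vojta \cite{RuVo20}.

\begin{theorem}
\label{theorem:Ru-Vojta}
Suppose that $X$, $L$ and the $D_i$ are defined over a number field $k$, that $L$ is big, and that the $D_i$ intersect properly. Then for every $\eps>0$ one has
$$
\sum_{i=1}^{q}\beta\big(L,D_i\big)\,m_\Sigma\big(x,D_i\big)\le(1+\eps)\,h_L(x)+O(1)
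$$
for all $x\in X(k)$ outside a proper closed subset. Over $\mathbb{C}$, the same inequality holds for every Zariski dense entire curve $f\colon\mathbb{C}\to X$, with $m_f(r,D_i)$ and $T_{f,L}(r)$ in place of $m_\Sigma(x,D_i)$ and $h_L(x)$, for all $r$ outside a set of finite measure.
\end{theorem}

Theorems~\ref{theorem:main} and~\ref{theorem:multiplier} allow us to drop the assumption on the position of the divisors.

\begin{theorem}
\label{theorem:arithmetic}
Suppose that $X$, $L$ and the $D_i$ are defined over a number field $k$, and that $L$ is big. Fix $\eps>0$. Then the following assertions hold for all $x\in X(k)$ outside a proper closed subset:
\begin{itemize}
\item if $(X,\sum a_iD_i)$ is log canonical, then
$$
\sum_{i=1}^{q}a_i\,\beta\big(L,D_i\big)\,m_\Sigma\big(x,D_i\big)\le(1+\eps)\,h_L(x)+O(1);
$$
\item if $D=D_1+\ldots+D_q$ and $\beta=\min_i\beta(L,D_i)$, then
$$
m_\Sigma\big(x,D\big)-m_\Sigma\big(x,\J^-(D)\big)\le\frac{1+\eps}{\beta}\,h_L(x)+O(1).
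$$
\end{itemize}
Both inequalities also hold for Zariski dense entire curves, in the sense of Theorem~\ref{theorem:Ru-Vojta}.
\end{theorem}

The second inequality is the multiplier ideal form of Vojta's conjecture for rational points (see \cite{Vo12}), with $L/\beta$ in place of $-K_X$. Hence that conjecture holds for $D$ whenever $X$ is a Fano variety and $\beta(-K_X,D_i)\ge 1$ for all $i$, however the $D_i$ meet.

Divisors in special position have been considered before. Quang \cite{Qu22} and Heier and Levin \cite{HeLe} allow arbitrary position, but their coefficients come from degrees or Seshadri constants rather than from the numbers $\beta(L,D_i)$. Huang, Levin and Xiao \cite{HLX} treat triple points on surfaces by means of the constants $\beta$ of these points. In Theorem~\ref{theorem:arithmetic}, only the constants of the $D_i$ themselves occur, and the position of the $D_i$ enters through local invariants that do not depend on~$L$.

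\begin{corollary}
\label{corollary:integral}
Suppose that the $D_i$ are ample, that $(X,\sum a_iD_i)$ is log canonical, and that $\sum a_i>2n$. Then no entire curve in $X\setminus\bigcup D_i$ is Zariski dense. If these data are defined over a number field, then no set of $\Sigma$-integral points of $X\setminus\bigcup D_i$ is Zariski dense.
\end{corollary}

\begin{example}
\label{example:multiple-points}
Suppose that the $D_i$ are smooth and ample, and have simple normal crossings outside finitely many points. Suppose that at most $\delta$ of them pass through each of these points, where $\delta\ge n$, and that their tangent hyperplanes there are in general position. Blowing up these points, we see that $(X,\frac{n}{\delta}\sum D_i)$ is log canonical. So Corollary~\ref{corollary:integral} applies as soon as $q>2\delta$. For comparison, Autissier needs $q\ge 2n$ for divisors that intersect properly (see \cite{Au11}), and $q\ge n\delta$ if one only knows that at most $\delta$ of them meet (see \cite{Au09}).
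\end{example}

Let us say what is not done here. We do not settle the conjecture of \cite{ChSh08} that global log canonical thresholds are rational and attained, and we compute none of the thresholds left open there. Our Diophantine results use Theorem~\ref{theorem:Ru-Vojta}, and therefore Schmidt's subspace theorem. The new input is geometric.

Section~\ref{section:preliminaries} collects the results we quote. In Section~\ref{section:Wronskians}, we bound average vanishing orders on log Fano fibrations. The use of Wronskians there goes back to H.~Cartan, and the positivity comes from a theorem of Campana and P\u{a}un. In Section~\ref{section:contractions}, we apply this bound to the exceptional divisor of an extremal contraction, restricting the linear system as Abban and Zhuang do in \cite{AbZh22}. In Sections~\ref{section:lc} and~\ref{section:multiplier}, we deduce Theorems~\ref{theorem:main} and~\ref{theorem:multiplier} by following a minimal model program backwards. Section~\ref{section:arithmetic} contains the applications.

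\section{Preliminaries}
\label{section:preliminaries}

Let $V$ be a normal variety, and let $M$ be a $\Q$-divisor on $V$. Let $U\ne 0$ be a finite-dimensional space of rational functions such that $\mathrm{div}(u)+M\ge 0$ for all non-zero $u\in U$. For a prime divisor $Q\subset V$, put
$$
S\big(U,Q\big)=\max\ \frac{1}{N}\sum_{b=1}^{N}\ord_Q\Big(\mathrm{div}(u_b)+M\Big),
$$
where the maximum is taken over all bases $u_1,\ldots,u_N$ of $U$.

\begin{remark}
\label{remark:bases}
The maximum is attained by every basis that is \emph{adapted} to $Q$, which means that each step of the filtration of $U$ by $\ord_Q$ is spanned by a part of the basis. So this notation agrees with Definition~\ref{definition:S}. Any two filtrations of a finite-dimensional vector space have a common adapted basis.
\end{remark}

We need Shokurov's description of the different (see \cite[\S3]{Sho93}, \cite[Chapter~16]{Ko92}).

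\begin{theorem}
\label{theorem:adjunction}
Let $(Y,\Gamma)$ be a $\Q$-factorial dlt pair, where $\Gamma=E+\sum_{P\ne E}\gamma_PP$ and $E$ is prime. Then $E$ is normal, and $(K_Y+\Gamma)\vert_E=K_E+\Gamma_E$ for a log canonical pair $(E,\Gamma_E)$. For every prime divisor $Q\subset E$, there is a positive integer $m$ such that
\begin{itemize}
\item the numbers $k_P=m\cdot\ord_Q(P\vert_E)$ are integers;
\item the coefficient of $Q$ in $\Gamma_E$ is $1-\frac{1}{m}+\frac{1}{m}\sum_{P\ne E}\gamma_Pk_P$.
\end{itemize}
\end{theorem}

Let $F$ be a smooth variety, and let $\Delta=\sum\delta_QQ$ be a divisor with simple normal crossing support such that $0<\delta_Q\le 1$. Let $\kappa\colon\hat{F}\to F$ be a Kawamata cover adapted to $\Delta$, so that $\kappa^*\Delta$ is integral. The orbifold cotangent bundle $\hat{\Omega}$ is a vector bundle on $\hat{F}$ with determinant $\kappa^*(K_F+\Delta)$. Over a general point of a component $Q=\{z=0\}$, it is generated by $\kappa^*\Omega^1_F$ and by the pull-back of $dz/z^{\delta_Q}$. The following result is \cite[Theorem~1.3]{CaPa19}.

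\begin{theorem}
\label{theorem:Campana-Paun}
Suppose that $K_F+\Delta$ is pseudo-effective, and let $\alpha$ be a movable curve class on $F$. Then every torsion free quotient of every tensor power of $\hat{\Omega}$ has non-negative degree on~$\kappa^*\alpha$.
\end{theorem}

If in addition $(K_F+\Delta)\cdot\alpha=0$, then all tensor powers of $\hat{\Omega}$ have degree zero on $\kappa^*\alpha$. This gives the following.

\begin{corollary}
\label{corollary:Campana-Paun}
In this case, every subsheaf of every tensor power of $\hat{\Omega}$ has non-positive degree on~$\kappa^*\alpha$.
\end{corollary}

Finally, we describe the minimal model programs that we use.

\begin{remark}
\label{remark:MMP}
Let $\pi\colon Y\to X$ be a log resolution of $\sum D_i$ that is an isomorphism outside $\bigcup D_i$. Let $\bar{D}_i$ be the proper transform of $D_i$, and let $E_1,\ldots,E_l$ be the exceptional divisors. Put
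$$
\Gamma=\sum c_i\bar{D}_i+\sum E_j,
$$
where $0<c_i\le 1$. For $0<\eps\ll 1$, the pair $(Y,\Gamma-\eps\pi^*\sum D_i)$ is klt. Its boundary is numerically equivalent to $\Gamma$ over $X$, and it is big over $X$ because $\pi$ is birational. Thus, by \cite[Corollary~1.4.2]{BCHM}, we can run a $(K_Y+\Gamma)$-minimal model program with scaling over $X$, and it terminates. All its steps are $\Q$-factorial and dlt with respect to the transforms of $\Gamma$ (see \cite[\S3.7]{KoMo98}). Only the divisors $E_j$ can be contracted.

Suppose that $(X,\sum c_iD_i)$ is klt. Then $K_Y+\Gamma$ is numerically equivalent over $X$ to a combination of all the $E_j$ with positive coefficients. By the negativity lemma, the program contracts all of them.
\end{remark}

\section{Wronskians}
\label{section:Wronskians}

Let $V$, $M$ and $U$ be as in Section~\ref{section:preliminaries}, and put $N=\dim U$.

\begin{lemma}
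\label{lemma:Wronskian}
Suppose that $M$ is integral. Then, on the smooth locus of $V$, there is a non-zero section
$$
\omega\in H^0\Big(\O_V\big(NM\big)\otimes\big(\Omega^1_V\big)^{\otimes k}\Big)
$$
for some $k\ge 0$ with the following property. Let $Q$ be a prime divisor, and let $z=z_1,z_2,\ldots$ be local coordinates at its general point such that $Q=\{z=0\}$. Let $c$ be the coefficient in $\omega$ of a tensor $dz_{i_1}\otimes\ldots\otimes dz_{i_k}$ in which $dz$ occurs exactly $j$ times. Then
$$
\ord_Q(c)+\delta j\ge\delta N S\big(U,Q\big)
$$
for every $\delta\in[0,1]$.
\end{lemma}

\begin{proof}
We regard $U$ as a space of sections of $\O_V(M)$. Put $K=\mathbb{C}(V)$. Let $U^i\subseteq U\otimes_{\mathbb{C}}K$ be the kernel of the $K$-linear map that takes jets of order less than $i$ at the generic point. Then $U^0=U\otimes K$, and $U^i=0$ for $i\gg 0$. Put $r_i=\dim_K U^i/U^{i+1}$.

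Taking jets of order $i$ embeds $U^i/U^{i+1}$ into the generic fiber of
$$
\O_V\big(M\big)\otimes\mathrm{Sym}^i\Omega^1_V\subseteq\O_V\big(M\big)\otimes\big(\Omega^1_V\big)^{\otimes i}.
$$
Hence the line
$$
\Lambda^NU\otimes K\cong\bigotimes_i\Lambda^{r_i}\big(U^i/U^{i+1}\big)
$$
embeds into the generic fiber of $\O_V(NM)\otimes(\Omega^1_V)^{\otimes k}$, where $k=\sum ir_i$. Let $\omega$ be the image of a generator of $\Lambda^NU$.

Trivialize $\O_V(M)$ locally, and take $k$ local vector fields. Divide them into $N$ groups according to the above tensor product, so that $r_i$ groups consist of $i$ fields. Composing the fields in each group, we get differential operators $P_1,\ldots,P_N$. Let $s_1,\ldots,s_N$ be any basis of $U$. Up to a non-zero constant factor, the value of $\omega$ on our vector fields is
$$
\det\Big(P_a\big(s_b\big)\Big)_{1\le a,b\le N}.
$$
Indeed, extend each $P_a\colon U\to K$ to a $K$-linear function on $U\otimes K$. An operator of order $i$ then vanishes on $U^{i+1}$ and acts on $U^i/U^{i+1}$ through its symbol. So the matrix is block triangular in a $K$-basis compatible with the subspaces $U^i$, and the formula follows.

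In particular, the section $\omega$ is regular, so that $\ord_Q(c)\ge 0$.

Now take a basis adapted to $Q$, and use the fields $z\,\partial/\partial z$ and $\partial/\partial z_i$ for $i\ge 2$. They do not decrease the order of vanishing along $Q$. Thus the $b$-th column of the matrix vanishes along $Q$ to order at least $\ord_Q(s_b)$, which gives
$$
\ord_Q(c)+j\ge NS\big(U,Q\big).
$$
It remains to add the two inequalities with the weights $1-\delta$ and $\delta$.
\end{proof}

Let $\Delta=\sum\delta_QQ$ be an effective divisor such that $(V,\Delta)$ is log canonical. Let $\psi\colon V\to B$ be a surjective morphism with $\dim B<\dim V$. Let $F$ be a connected component of a general fiber of $\psi$, and let $C\subseteq F$ be a general complete intersection curve. Then $C$ lies in the smooth locus of $V$, so we can intersect it with any $\Q$-divisor.

\begin{lemma}
\label{lemma:Fano}
Suppose that $-(K_V+\Delta)$ is $\psi$-ample. Then
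$$
M\cdot C\ge\sum_Q\delta_Q\,S\big(U,Q\big)\,Q\cdot C.
$$
\end{lemma}

\begin{proof}
Write $M=\lfloor M\rfloor+\sum\mu_QQ$. If we replace $M$ by $\lfloor M\rfloor$, the left hand side drops by $\sum\mu_QQ\cdot C$, and the right hand side drops by $\sum\delta_Q\mu_QQ\cdot C$. Since $\delta_Q\le 1$, we may assume that $M$ is integral. Let $\omega$ be the section from Lemma~\ref{lemma:Wronskian}. It does not vanish identically along $F$, because $F$ is general.

Put $\Delta_F=\Delta\vert_F$. The variety $F$ is normal, the pair $(F,\Delta_F)$ is log canonical, and $-(K_F+\Delta_F)$ is ample. Take a general effective divisor $H\sim_{\Q}-(K_F+\Delta_F)$ such that $(F,\Delta_F+H)$ is log canonical.

By generic smoothness, there is an open subset $F^\circ\subseteq F$, with complement of codimension at least two, along which the following conditions hold:
\begin{itemize}
\item the variety $V$ and the morphism $\psi$ are smooth;
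\item the divisor $\Supp(\Delta)$ is smooth and transversal to $F$;
\item the divisor $\Supp(\Delta_F+H)$ is smooth.
\end{itemize}
We may assume that $C\subset F^\circ$. Let $\tilde{F}\to F$ be a log resolution of $(F,\Delta_F+H)$ that is an isomorphism over $F^\circ$. Let $\tilde{\Delta}$ be the sum of the proper transform of $\Delta_F+H$ and all exceptional divisors. By log canonicity, the divisor $K_{\tilde{F}}+\tilde{\Delta}$ is $\Q$-linearly equivalent to an effective exceptional divisor. So it is pseudo-effective and has degree zero on the movable curve $C$. Let $\kappa\colon\hat{F}\to\tilde{F}$ and $\hat{\Omega}$ be an adapted cover and the orbifold cotangent bundle of $(\tilde{F},\tilde{\Delta})$.

On $\kappa^{-1}(F^\circ)$, let $\mathcal{E}$ be the vector bundle generated by $\kappa^*(\Omega^1_V\vert_{F^\circ})$ and by the pull-backs of $dz/z^{\delta_Q}$, where $z$ is a local equation of a component $Q$ of $\Delta$. Put
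$$
R=N\Big(\sum_Q\delta_Q\,S\big(U,Q\big)\,Q-M\Big)\Big\vert_{F^\circ}.
$$
The divisor $\kappa^*R$ is integral. Let us rewrite $\omega$ in terms of $dz/z^{\delta_Q}$ instead of $dz$. Then the coefficient $c$ in Lemma~\ref{lemma:Wronskian} is multiplied by $z^{\delta_Qj}$. So that lemma says that $\omega$ defines a non-zero map
$$
\O\big(\kappa^*R\big)\longrightarrow\mathcal{E}^{\otimes k}.
$$

The conormal bundle of $F^\circ$ in $V$ is trivial. By transversality, its pull-back is a subbundle of $\mathcal{E}$, and the quotient is a subsheaf of $\hat{\Omega}$. Thus $\mathcal{E}^{\otimes k}$ has a filtration whose quotients embed into tensor powers of $\hat{\Omega}$. We obtain a non-zero map $\O(\kappa^*R)\to\hat{\Omega}^{\otimes j}$ on $\kappa^{-1}(F^\circ)$ for some $j\ge 0$.

The saturation of its image extends to a rank one subsheaf of $\hat{\Omega}^{\otimes j}$ on $\hat{F}$. Since $C\subset F^\circ$, the degree of this subsheaf on $\kappa^*C$ is at least $\deg(\kappa)\,R\cdot C$. Then $R\cdot C\le 0$ by Corollary~\ref{corollary:Campana-Paun}, which is the required inequality.
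\end{proof}

\section{Divisorial contractions}
\label{section:contractions}

We return to the notation of Section~\ref{section:intro}. Let $\pi\colon Y\to X$ be a birational morphism with $Y$ normal. For a divisor $\Gamma=\sum\gamma_PP$ on $Y$, put
$$
\Theta\big(\Gamma\big)=\sum_P\gamma_P\,S\big(W,P\big)\,P.
$$

\begin{lemma}
\label{lemma:contraction}
Suppose that $(Y,\Gamma)$ is $\Q$-factorial and dlt. Let $\phi\colon Y\to Y'$ be the contraction of a $(K_Y+\Gamma)$-negative extremal ray over $X$. Suppose that $\phi$ contracts a divisor $E$ with $\gamma_E=1$. Then
$$
\Theta\big(\Gamma\big)\ge\phi^*\Theta\big(\phi_*\Gamma\big).
$$
\end{lemma}

\begin{proof}
The two sides differ by a multiple of $E$, and $-E$ is $\phi$-ample. So it is enough to find a curve $C$ contracted by $\phi$ such that $\Theta(\Gamma)\cdot C\le 0$.

Choose a divisor $L_Y\sim\pi^*L$ whose support does not contain $E$, and regard the elements of $W$ as rational functions $s$ with $\mathrm{div}(s)+L_Y\ge 0$. Choose a rational function $x$ with $\ord_E(x)=1$, and put $E'=E-\mathrm{div}(x)$. For every integer $t\ge 0$, put
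$$
M_t=\big(L_Y-tE'\big)\big\vert_E,\qquad U_t=\Big\{\big(s/x^t\big)\big\vert_E\ \Big\vert\ s\in W,\ \ord_E(s)\ge t\Big\}.
$$
The spaces $U_t$ are the graded pieces of the filtration of $W$ by $\ord_E$. If $\ord_E(s)=t$ and $\bar{s}=(s/x^t)\vert_E$, then
\begin{equation}
\label{equation:restriction}
\mathrm{div}\big(\bar{s}\big)+M_t=\Big(\mathrm{div}(s)+L_Y-tE\Big)\Big\vert_E\ge 0.
\end{equation}
Put $w_t=\dim U_t/\dim W$. Then $\sum w_t=1$ and $\sum tw_t=S(W,E)$. For a prime divisor $Q\subset E$, put
$$
\nu_Q=\sum_{U_t\ne 0}w_t\,S\big(U_t,Q\big),
$$
where $S(U_t,Q)$ is taken with respect to $M_t$.

Write $\Gamma_E=\sum\delta_QQ$ as in Theorem~\ref{theorem:adjunction}. Let us apply Lemma~\ref{lemma:Fano} to the pair $(E,\Gamma_E)$, the morphism $E\to\phi(E)$ and each non-zero $U_t$, with one and the same curve $C$. Adding the results with the weights $w_t$ and using $L_Y\cdot C=0$, we get
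\begin{equation}
\label{equation:curve}
-S\big(W,E\big)\,E\cdot C\ge\sum_Q\delta_Q\nu_Q\,Q\cdot C.
\end{equation}

Fix $Q$, and let $m$ and $k_P$ be as in Theorem~\ref{theorem:adjunction}. Put $\sigma=\sum_{P\ne E}\gamma_Pk_P$. Since $\delta_Q\le 1$, we have $\sigma\le 1$. Therefore
$$
\delta_Q=1-\frac{1-\sigma}{m}\ge\sigma.
$$

Let $P\ne E$ be a component of $\Gamma$ with $k_P\ge 1$. By Remark~\ref{remark:bases}, there is a basis $\{s_b\}$ of $W$ adapted to both $E$ and $P$. The functions $\bar{s}_b$ form bases of the spaces $U_t$. For $s=s_b$, the coefficient of $Q$ in the divisor \eqref{equation:restriction} is at least $\ord_P(\mathrm{div}(s_b)+L_Y)\,k_P/m$. Averaging over $b$, we see that
$$
\nu_Q\ge\frac{k_P}{m}\,S\big(W,P\big)\ge\frac{1}{m}\,S\big(W,P\big).
$$
The basis depends on $P$, but the number $\nu_Q$ does not. Hence
$$
\delta_Q\nu_Q\ge\sum_{P\ne E}\gamma_Pk_P\nu_Q\ge\sum_{P\ne E}\gamma_P\,S\big(W,P\big)\,\ord_Q\big(P\vert_E\big).
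$$
Substituting this into \eqref{equation:curve}, we obtain
$$
-S\big(W,E\big)\,E\cdot C\ge\sum_{P\ne E}\gamma_P\,S\big(W,P\big)\,P\cdot C,
$$
which means that $\Theta(\Gamma)\cdot C\le 0$.
\end{proof}

\begin{corollary}
\label{corollary:backwards}
Let $(Y,\Gamma)\dasharrow(Y',\Gamma')$ be a minimal model program as in Remark~\ref{remark:MMP}, and let $\pi'\colon Y'\to X$ be the induced morphism. Let $G$ be a $\Q$-divisor on $X$ such that $\Theta(\Gamma')\ge\pi'^*G$. Then $\Theta(\Gamma)\ge\pi^*G$.
\end{corollary}

\begin{proof}
We pass through the steps in reverse order. A flip does not change the coefficients of either side. For a divisorial contraction, we pull back the inequality and use Lemma~\ref{lemma:contraction}.
\end{proof}

\section{Log canonical pairs}
\label{section:lc}

In this section we prove Theorem~\ref{theorem:main}.

Since $X$ is smooth, the pair $(X,(1-\eps)\sum a_iD_i)$ is klt for $0<\eps<1$. The required inequality is preserved under limits, so we may assume that $(X,\sum a_iD_i)$ is klt. We may also assume that the center of $E$ lies in $\bigcup D_i$, because otherwise the right hand side is zero. Then there is a log resolution $\pi\colon Y\to X$ as in Remark~\ref{remark:MMP} such that $E$ is one of the divisors $\bar{D}_i$ or $E_j$. Put
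$$
\Gamma=\sum a_i\bar{D}_i+\sum E_j,\qquad G=\sum a_i\,S\big(W,D_i\big)\,D_i.
$$

Run a $(K_Y+\Gamma)$-minimal model program $(Y,\Gamma)\dasharrow(Y',\Gamma')$ over $X$. By Remark~\ref{remark:MMP}, the morphism $\pi'\colon Y'\to X$ has no exceptional divisors. Thus $\Theta(\Gamma')=\pi'^*G$, and Corollary~\ref{corollary:backwards} gives $\Theta(\Gamma)\ge\pi^*G$. The coefficient of $E$ in $\Theta(\Gamma)$ is at most $S(W,E)$. Hence $S(W,E)\ge\ord_E(G)$, and Theorem~\ref{theorem:main} is proved.

\section{Multiplier ideals}
\label{section:multiplier}

In this section we prove Theorem~\ref{theorem:multiplier}. Put $b=\min_iS(W,D_i)$.

As before, we may assume that $E$ is one of the divisors $\bar{D}_i$ or $E_j$ on a log resolution $\pi\colon Y\to X$ as in Remark~\ref{remark:MMP}. For $0<t\le 1$, put
$$
\Gamma(t)=t\sum\bar{D}_i+\sum E_j.
$$
We use the same symbols for the transforms of these divisors on other models. Note that
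\begin{equation}
\label{equation:discrepancy}
K_Y+\Gamma(t)-\pi^*K_X=t\sum\bar{D}_i+\sum A\big(E_j\big)E_j.
\end{equation}
Run a $(K_Y+\Gamma(1))$-minimal model program over $X$, and let $\pi'\colon Y'\to X$ be its result.

\begin{lemma}
\label{lemma:essential}
Suppose that $E_j$ is not contracted by $Y\dasharrow Y'$. Then $S(W,E_j)\ge bA(E_j)$.
\end{lemma}

\begin{proof}
Take a rational number $t_0$ with $0<t_0<\lct(X,D)$. The divisor $K_{Y'}+\Gamma(1)$ is nef over $X$. Run a $(K_{Y'}+\Gamma(t_0))$-minimal model program
$$
Y'=Y_1\dasharrow Y_2\dasharrow\ldots
$$
over $X$ with scaling of $(1-t_0)\sum\bar{D}_i$. For $0<\eps\ll 1$, both $\Gamma(t_0)-\eps\pi'^*D$ and $\Gamma(1)-\eps\pi'^*D$ are klt boundaries on $Y'$. So, as in Remark~\ref{remark:MMP}, this program terminates and contracts all divisors that are exceptional over $X$.

Let $R_k$ be the ray used at the $k$-th step. There are rational numbers $1\ge t_1\ge t_2\ge\ldots>t_0$ such that
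$$
\big(K_{Y_k}+\Gamma(t_k)\big)\cdot R_k=0>\big(K_{Y_k}+\Gamma(t_0)\big)\cdot R_k.
$$
Thus, for $t_0\le t<t_k$, the first $k$ steps are steps of a $(K_{Y'}+\Gamma(t))$-minimal model program. In particular, the pair $(Y_k,\Gamma(t))$ is dlt.

We use descending induction on $k$. Suppose that the $k$-th step $\phi\colon Y_k\to Y_{k+1}$ contracts $E_j$, and that the assertion holds for all divisors $E_h$ that survive on $Y_{k+1}$. Apply Lemma~\ref{lemma:contraction} to $\Gamma(t)$, and let $t$ tend to $t_k$. We get
$$
S\big(W,E_j\big)\ge\ord_{E_j}\Big(\phi^*\Theta\big(\phi_*\Gamma(t_k)\big)\Big)\ge b\cdot\ord_{E_j}\Big(\phi^*\Big(t_k\sum\bar{D}_i+\sum A\big(E_h\big)E_h\Big)\Big),
$$
where the sums are taken on $Y_{k+1}$. For $t=t_k$, the transform on $Y_k$ of the divisor \eqref{equation:discrepancy} has degree zero on $R_k$. So it is the pull-back of its image on $Y_{k+1}$. Hence the right hand side equals $bA(E_j)$.
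\end{proof}

Choose an ample divisor $H$ such that $\J^-(D)\otimes\O_X(H)$ is globally generated, and let $B$ be the divisor of a general section of this sheaf. Then $\ord_E(B)=\ord_E(\J^-(D))$. By the definition of the multiplier ideal, we have
$$
\ord_{E_j}\big(B\big)+A\big(E_j\big)\ge\ord_{E_j}\big(D\big)
$$
for every $j$. Put $G=b(D-B)$. The coefficient of $\pi'^*G$ is at most $bA(E_j)$ along $E_j$, at most $b$ along $\bar{D}_i$, and non-positive along any other prime divisor. Therefore $\Theta(\Gamma(1))\ge\pi'^*G$ on $Y'$ by Lemma~\ref{lemma:essential}.

Now Corollary~\ref{corollary:backwards} gives $\Theta(\Gamma(1))\ge\pi^*G$ on $Y$. Comparing the coefficients of $E$, we obtain Theorem~\ref{theorem:multiplier}.

\section{Rational points and entire curves}
\label{section:arithmetic}

\begin{proof}[Proof of Theorem~\ref{theorem:arithmetic}]
Put $D=\sum D_i$. Let $\pi\colon Y\to X$ be a log resolution of $D$ and $\J^-(D)$, and let $Z$ be the effective divisor such that $\J^-(D)\O_Y=\O_Y(-Z)$. Enlarging $k$, we may assume that $\pi$ and all components of $\pi^*D$ are defined over $k$. Put
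$$
\Xi=\sum_P\beta\big(L,P\big)\,P,
$$
where $P$ runs over these components. They intersect properly, and $\pi^*L$ is big. By Theorem~\ref{theorem:Ru-Vojta}, we have
$$
m_\Sigma\big(y,\Xi\big)\le(1+\eps)\,h_L\big(\pi(y)\big)+O(1)
$$
for all $y\in Y(k)$ outside a proper closed subset.

Apply Theorems~\ref{theorem:main} and~\ref{theorem:multiplier} to $W=H^0(X,mL)$, divide by $m$, and take lower limits. We get
$$
\Xi\ge\pi^*\Big(\sum a_i\,\beta\big(L,D_i\big)D_i\Big)\qquad\text{and}\qquad\Xi\ge\beta\,\big(\pi^*D-Z\big),
$$
respectively. The proximity function of an effective divisor is bounded below outside its support, and $m_\Sigma(y,Z)=m_\Sigma(\pi(y),\J^-(D))+O(1)$. This gives both assertions.

A Zariski dense entire curve in $X$ lifts to $Y$, and the same argument applies to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:integral}]
We choose the polarization in the manner of \cite{Le09} and \cite{Au09}. Put $a=\sum a_i$ and $L=\sum t_iD_i$ for real $t_i\ge 0$. The set where $L^n=1$ is compact, because the $D_i$ are ample. Take a point of this set at which $\prod t_i^{a_i}$ is maximal. Then all $t_i$ are positive, and the method of Lagrange multipliers gives
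$$
\frac{t_i\,L^{n-1}\cdot D_i}{L^n}=\frac{a_i}{a}<\frac{a_i}{2n}
$$
for every $i$. After a small perturbation and a rescaling, we may assume that the $t_i$ are positive integers and that the left hand side is still less than $a_i/(2n)$.

Siu's inequality $\vol(L-tD_i)\ge L^n-nt\,L^{n-1}\cdot D_i$ (see \cite[Theorem~2.2.15]{La04}) gives
$$
a_i\,\beta\big(L,D_i\big)\ge\frac{a_i\,L^n}{2n\,L^{n-1}\cdot D_i}>t_i.
$$
Take $\eps>0$ such that $a_i\beta(L,D_i)\ge(1+2\eps)t_i$ for every $i$. On a set of $\Sigma$-integral points, we have $\sum t_im_\Sigma(x,D_i)=h_L(x)+O(1)$. By Theorem~\ref{theorem:arithmetic}, the height $h_L$ is bounded on the part of this set that lies outside a proper closed subset. This part is finite, because $L$ is ample.

Similarly, for a Zariski dense entire curve $f$ that omits the $D_i$, the increasing function $T_{f,L}(r)$ would be bounded. This is impossible, because $f$ is not constant.
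\end{proof}

\end{document}
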